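\documentclass{amsart}
\usepackage{amssymb}

\title{Unconditional lower bounds for mixed moments of principal $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11M41, 11M06, 11F66}

\newtheorem{Th}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Lemma}{Lemma}

\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\meas}{meas}

\begin{document}

\begin{abstract}
We prove the conjectured lower bound for every mixed moment on the
critical line of a product of cuspidal automorphic $L$-functions
(Theorem~\ref{Th1}). The degrees and the positive real exponents are
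arbitrary, the factors may be shifted independently, and no unproved
hypothesis is used. This answers a question of Hagen and removes the
Riemann hypothesis from Curran's lower bound for shifted moments of
$\zeta(s)$. The theorem applies to all intervals of length
$H\geq c\log\log T$ at height $T$, so it also gives the bound
$(\log H)^{k^2}$ expected by Ramachandra for irrational $k$. In intervals
of length $T^\ep$ we obtain, moreover, a Gaussian lower bound for the
large deviations of the logarithm of the product (Theorem~\ref{Th2}).
\end{abstract}

\maketitle

\section{Introduction}

The moment conjectures of Conrey, Farmer, Keating, Rubinstein and Snaith
\cite{CFKRS}, together with the expected independence of distinct
primitive $L$-functions, predict that
\begin{equation}\label{conj}
\int_T^{2T}\prod_{j=1}^r|L(1/2+it,\pi_j)|^{2k_j}\,dt\asymp
T(\log T)^{k_1^2+\dots+k_r^2}
\end{equation}
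for distinct cuspidal representations $\pi_j$ of $GL_{m_j}$ over $\QQ$ and
real $k_j>0$. Hagen \cite{Ha1} proved this under the generalized Riemann
hypothesis (GRH) and the Ramanujan conjecture. The upper bound contains the
Lindel\"of hypothesis, but the lower bound has a long unconditional
history. For $\zeta(s)$ it is due to Ramachandra \cite{Ra1} when $2k$ is an
integer, to Heath-Brown \cite{HB} when $k$ is rational, to Radziwi\l\l\ and
Soundararajan \cite{RS1} when $k\geq1$, and to Heap and Soundararajan
\cite{HS} when $0<k<1$. Akbary and Fodden \cite{AF} treated more general
$L$-functions with rational exponents. The strongest results so far are
those of Gun, Kumar and Thakur \cite{GKT}, whose method works in any degree
provided that the ratios $k_j/k_l$ are rational, and of Hagen \cite{Ha2},
who allows all real exponents provided that the factors come from Dirichlet
characters or holomorphic modular forms. Hagen asks in \cite{Ha2} whether
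arbitrary exponents can be handled in arbitrary degree.

Two refinements of the problem have also been studied. One can shift the
factors by different amounts, as proposed by Chandee \cite{Ch}. Here sharp
lower bounds for all real exponents were obtained for $\zeta(s)$ by Curran
\cite{Cu2} under the Riemann hypothesis, and for Dedekind zeta functions by
Durkan, Karak and Mahatab \cite{DKM} under GRH. One can also shorten the
interval. Ramachandra expected that the mean of $|\zeta(1/2+it)|^{2k}$ over
$[T,T+H]$ is $\gg(\log H)^{k^2}$ even when $H$ is very small compared to
$T$, but for irrational $k$ his unconditional estimates lose a power of
$\log\log H$ (see \cite{Ra1,Ra2}).

In this note we prove the lower bound for all degrees, all positive
exponents and all shifts at once, in intervals as short as $c\log\log T$
(Theorem~\ref{Th1}). In longer intervals we show that the large values
responsible for the moments occur with at least the Gaussian frequency
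(Theorem~\ref{Th2}). For $\zeta(s)$ this was proved by Arguin and Creighton
\cite{AC}, following work of Arguin and Bailey \cite{AB2} off the critical
line. The proof in \cite{AC} uses twisted second and fourth moments, which
are not available in higher degree.

Like Heath-Brown \cite{HB} and the authors of \cite{GKT,Ha2}, we carry
information from the half plane of absolute convergence to a line slightly
to the right of the critical line. The obstacle for general exponents is
that $\prod_jL(s,\pi_j)^{k_j}$ branches at the hypothetical zeros off the
line, and no power of it need be single-valued. We get around this by
differentiating. Once the exponents are rescaled to be at least $1$, the
modulus of the derivative is single-valued and has a subharmonic logarithm.
This yields a pointwise comparison with a short Euler product that requires
no knowledge of the zeros. The Euler product is then studied by means of
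truncated exponentials over blocks of primes, a device of Harper \cite{Hp}
and of Radziwi\l\l\ and Soundararajan \cite{RS2}, combined with a
band-limited cutoff as in \cite{ABR,AB2}.

\section{Statement of results}

For $j=1,\dots,r$ fix a number field $F_j$, a unitary cuspidal automorphic
representation $\pi_j$ of $GL_{m_j}$ over $F_j$, and a real number $k_j>0$.
The $\pi_j$ need not be distinct. All constants may depend on these data.
Let $L_j(s)=L(s,\pi_j)$ be the finite part of the principal $L$-function,
and write
\[\log L_j(s)=\sum_{n=2}^\infty\frac{b_j(n)}{n^s},\qquad\Re s>1,\]
so that $b_j$ is supported on prime powers. Given real shifts
$t_1,\dots,t_r$ we put
\begin{equation}\label{defS}
b(n)=\sum_{j=1}^rk_jb_j(n)n^{-it_j},\qquad
S(x)=\sum_{n\leq x}\frac{|b(n)|^2}{n}.
\end{equation}

\begin{Th}\label{Th1}
There is a constant $c>0$ with the following property. If $T\geq16$,
$c\log\log T\leq H\leq T$ and $|t_1|,\dots,|t_r|\leq T$, then
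\begin{equation}\label{main}
\frac1H\int_0^H\prod_{j=1}^r
\left|L\left(\frac12+it+it_j,\pi_j\right)\right|^{2k_j}dt\gg e^{S(H)}.
\end{equation}
Both $c$ and the implied constant depend only on the $\pi_j$ and the $k_j$.
\end{Th}

Suppose that all the $F_j$ equal $\QQ$. Hypothesis H of Rudnick and Sarnak,
previously known for $m_j\leq4$ and proved in general by Jiang \cite{Ji},
gives
\begin{equation}\label{hypH}
\sum_p\frac{|b_j(p^\nu)|^2}{p^\nu}<\infty\qquad\text{for each }\nu\geq2.
\end{equation}
This is not needed for the theorems, but it allows us to evaluate $S(H)$.
The short calculation appears at the end of Section~\ref{sec3} and leads to
the following statements.

\begin{Cor}\label{Cor1}
If all the $F_j$ equal $\QQ$, then under the assumptions of
Theorem~\ref{Th1} the left hand side of \eqref{main} is
\[\gg\prod_{j,l=1}^r\left|L\left(1+\frac1{\log H}+i(t_j-t_l),
\pi_j\times\tilde\pi_l\right)\right|^{k_jk_l}.\]
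\end{Cor}

\begin{Cor}\label{Cor2}
Let $\pi_1,\dots,\pi_r$ be pairwise non-isomorphic unitary cuspidal
representations over $\QQ$, of any degrees, and let $k_1,\dots,k_r>0$. For
$T\geq16$ and $c\log\log T\leq H\leq T$,
\[\int_T^{T+H}\prod_{j=1}^r|L(1/2+it,\pi_j)|^{2k_j}\,dt\gg
H(\log H)^{k_1^2+\dots+k_r^2}.\]
\end{Cor}

\noindent{\bf Remark 1.} The case $H=T$ of Corollary~\ref{Cor2} is the lower
bound in \eqref{conj}, and the case $r=1$, $L_1=\zeta$ is the bound expected
by Ramachandra. When every $L_j$ is $\zeta$, Corollary~\ref{Cor1} contains
the main theorem of \cite{Cu2} without the Riemann hypothesis. Under that
hypothesis the matching upper bound on $[T,2T]$ is known \cite{Cu1}.

\medskip

\noindent{\bf Remark 2.} When $\pi_j$ is the trivial character, $L_j$ is the
Dedekind zeta function of $F_j$. Then $b_j(p)$ is the number of ideals of
norm $p$, and the higher prime powers contribute $O(1)$ to $S(H)$. Thus
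Theorem~\ref{Th1} bounds shifted moments of Dedekind zeta functions from
below without GRH, a problem also raised in \cite{Ha2}.

\medskip

The logarithm of $\prod_j|L_j(1/2+it+it_j)|^{k_j}$ should behave like a
normal variable with mean $0$ and variance $S(H)/2$. In the absence of
upper bounds for the moments, \eqref{main} does not tell us how often large
values occur. Our second result supplies this information.

\begin{Th}\label{Th2}
Fix $0<\ep\leq1$ and $K>0$. Let $T^\ep\leq H\leq T$ and
$|t_1|,\dots,|t_r|\leq T$, and assume that $T$ and $S=S(H)$ are
sufficiently large. Then, uniformly for $0\leq V\leq KS$,
\[\meas\Bigl\{t\in[0,H]:\sum_{j=1}^rk_j\log|L_j(1/2+it+it_j)|>V\Bigr\}
\gg\frac{H}{1+V/\sqrt S}\,e^{-V^2/S}.\]
The constants depend only on $\ep$, $K$, the $\pi_j$ and the $k_j$.
\end{Th}

\noindent{\bf Remark 3.} For a single $\pi$ over $\QQ$ and $k_1=1$ we have
$S=\log\log T+O(1)$. Hence, in every degree and for
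$0\leq V\leq K\log\log T$,
\[\meas\{t\in[T,2T]:\log|L(1/2+it,\pi)|>V\}\gg
T\int_V^\infty\frac{e^{-x^2/\log\log T}}{\sqrt{\log\log T}}\,dx.\]
For $\zeta(s)$ and $V\sim\alpha\log\log T$ with $0<\alpha<2$, this is the
true order of magnitude by \cite{AB1}.

\section{Proof of Theorem~\ref{Th1}}\label{sec3}

We use the standard analytic properties of $L_j$ (see \cite[Ch.~5]{IK}). It
is holomorphic apart from at most one pole, which lies on $\Re s=1$, and it
has polynomial growth in $\Re s\geq1/2$. We also need two estimates for the
coefficients: for some $\theta<1/2$,
\begin{equation}\label{coef}
b_j(n)\ll n^\theta,\qquad
\sum_{n\leq x}\frac{|b_j(n)|^2\log n}{n}\ll\log x\quad(x\geq2).
\end{equation}
The first is the bound of Luo, Rudnick and Sarnak \cite{LRS}, extended to
the ramified places in \cite{MS}. It shows that the ramified primes
contribute $O(1)$ to the second. By Cauchy's inequality the other primes
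contribute at most a constant times $-(L'/L)(1+1/\log x,\pi_j\times
\tilde\pi_j)$, with the ramified factors omitted, and this Rankin--Selberg
$L$-function has a simple pole at $s=1$ \cite{JS}. Clearly \eqref{coef}
holds for $b(n)$ as well, uniformly in the shifts.

Define
\[u(z)=\sum_{j=1}^rk_j\log|L_j(1/2+it_j+z)|,\qquad h=\frac{H}{8(r+1)}.\]
By taking $c$ large we may assume that $H$ is as large as we please. The
ordinates of the poles of the functions $L_j(1/2+it_j+z)$ cut $[0,H]$ into
at most $r+1$ pieces. So there is a closed interval $I\subset[0,H]$ of
length $4h$ at distance at least $1$ from these ordinates. Let $J$ be the
open middle half of $I$. The function $u$ is subharmonic in a neighborhood
of the strip $\Im z\in I$, and
\begin{equation}\label{convex}
u(z)\leq A\log T,\qquad\Re z\geq0,\quad\Im z\in I,
\end{equation}
for some constant $A$. We write
\[P[g](\si+it)=\frac1\pi\int_{-\infty}^\infty
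\frac{\si\,g(\tau)\,d\tau}{\si^2+(\tau-t)^2},\qquad\si>0,\]
for the Poisson integral, and we note that for $g\geq0$,
\begin{equation}\label{mono}
P[g](\si'+it)\leq\frac{\si'}{\si}P[g](\si+it),\qquad\si'\geq\si.
\end{equation}
Given parameters $\La\geq2$ and $e^\La\leq y\leq H$, put
\[\de=\frac{\La}{\log y},\qquad D(z)=\sum_{n\leq y}\frac{b(n)}{n^{1/2+z}},
\qquad\omega(t)=\frac1\pi\int_{-\infty}^\infty
\frac{\de\,|D(it+i\tau)-D(it)|}{\de^2+\tau^2}\,d\tau.\]
Thus $\omega(t)$ measures the oscillation of $D$ near $it$. Finally, for
real $V$ let
\[g_V(\tau)=\mathbf 1_I(\tau)\max\bigl(u(i\tau)-V,0\bigr).\]

Both theorems rest on the next two lemmas.

\begin{Lemma}\label{Lemma1}
Let $\La$ be sufficiently large, $t\in J$ and $V\geq-1/\de$. If
\[\Re D(it)\geq V+\La\qquad\text{and}\qquad\omega(t)\leq\sqrt\La,\]
then $P[g_V](\de+it)\geq1$.
\end{Lemma}

\begin{Lemma}\label{Lemma2}
Fix $K\geq2$. There is a constant $0<\eta<1$ such that the following holds
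with $y=H^\eta$, for every sufficiently large constant $\La$ and for $H$
sufficiently large in terms of $\La$. There is a number $\Delta\geq0$ with
$\Delta^2=S(H)+O(1)$ for which the sets
\[\cG_\la=\bigl\{t\in J:|\Re D(it)-\la\Delta^2|\leq\La,\
\omega(t)\leq\sqrt\La\bigr\}\]
satisfy
\[\meas\cG_\la\gg\frac{H}{1+\Delta}\,e^{-\la^2\Delta^2},
\qquad0\leq\la\leq K.\]
The implied constants may depend on $K$ and $\La$.
\end{Lemma}

Let us deduce Theorem~\ref{Th1}. Take $K=2$ and fix $\La$ so that both
lemmas apply. For $t\in\cG_\la$ we use Lemma~\ref{Lemma1} with
$V=\la\Delta^2-2\La$, which is at least $-1/\de$ for large $H$. Since
$e^{2u(i\tau)}\geq e^{2V}g_V(\tau)$, we obtain
\[P[\mathbf 1_Ie^{2u(i\,\cdot)}](\de+it)\gg e^{2\la\Delta^2},
\qquad t\in\cG_\la.\]
Put $\la_0=1$, and $\la_n=1+3\La n/\Delta^2$ for the integers
$1\leq n\leq\Delta/(3\La)$. These are $\gg1+\Delta$ numbers in $[1,2]$, the
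sets $\cG_{\la_n}$ are disjoint, and $(\la_n-1)^2\Delta^2\leq1$. Therefore
\[\int_Ie^{2u(it)}dt=
\int_{-\infty}^\infty P[\mathbf 1_Ie^{2u(i\,\cdot)}](\de+it)\,dt
\gg\frac{H}{1+\Delta}\sum_ne^{(2\la_n-\la_n^2)\Delta^2}\gg He^{\Delta^2},\]
which gives \eqref{main}.

The proof of Lemma~\ref{Lemma1} requires Cauchy's estimate for certain
multivalued functions. This is in the spirit of Ahlfors' extension of the
Schwarz lemma \cite{Ah}, and we include a direct proof.

\begin{Lemma}\label{Lemma3}
Let $G_0,\dots,G_r$ be holomorphic functions on a domain, none identically
zero, and let $\mu_0,\dots,\mu_r\geq1$. Put
\[w=\sum_j\mu_j\log|G_j|,\qquad\Psi=\sum_j\mu_j\frac{G_j'}{G_j},\qquad
v=w+\log|\Psi|.\]
Then $e^v$ extends continuously across the zeros of the $G_j$, and $v$ is
subharmonic or identically $-\infty$. If $w\leq B$ on a closed disc
$|z-z_0|\leq\rho$ in the domain, then $v(z_0)\leq B-\log\rho$.
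\end{Lemma}

\noindent\emph{Proof of Lemma~\ref{Lemma3}.} We may assume that $\Psi$ is
not identically zero. Near any point $a$, the function $w$ is
$\mu\log|z-a|$ plus a harmonic function. Either $\mu=0$ and $\Psi$ is
holomorphic at $a$, or $\mu\geq1$ and $\Psi$ has a simple pole there. In
both cases $v$ is a nonnegative multiple of $\log|z-a|$ plus a harmonic
function, and the first assertion follows.

For the second we normalize so that $z_0=0$, $\rho=1$ and $B=0$. By
continuity we may assume that no $G_j$ vanishes at the center or on the
boundary. Then
\[w(z)=\Re f(z)+\sum_n\beta_n\log\left|\frac{z-a_n}{1-\overline{a}_nz}\right|\]
with finitely many $0<|a_n|<1$ and $\beta_n\geq1$, where $f$ is holomorphic
and $\Re f\leq0$ by the maximum principle. Let $x_0=-\Re f(0)$,
$x_n=-\log|a_n|$ and $x=x_0+\sum_n\beta_nx_n=-w(0)$. Carath\'eodory's
inequality gives $|f'(0)|\leq2x_0$, and the logarithmic derivative at $0$
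of the $n$-th Blaschke factor has modulus $2\sinh x_n$. As $\sinh$ is
convex on $[0,\infty)$ and vanishes at $0$,
\[|\Psi(0)|\leq2\sinh x_0+2\sum_n\sinh(\beta_nx_n)\leq2\sinh x\leq e^x.\]
This says that $v(0)\leq0$.\qed

\medskip

\noindent\emph{Proof of Lemma~\ref{Lemma1}.} The implied constants in this
proof do not depend on $\La$. Suppose, to the contrary, that
$P[g_V](\de+it)<1$. Let $\ka=\min_jk_j$, and define $w$, $\Psi$, $v$ as in
Lemma~\ref{Lemma3} with
\[G_0=e^{-D/\ka},\quad\mu_0=1,\qquad
G_j(z)=L_j(1/2+it_j+z),\quad\mu_j=k_j/\ka.\]
Then $\ka w=u-\Re D$. For $\Re z\geq2$ this is the real part of
$\sum_{n>y}b(n)n^{-1/2-z}$, so \eqref{coef} gives
\begin{equation}\label{right}
w(z)\ll1/y,\qquad\Psi(z)\ll1/y,\qquad\Re z\geq2.
\end{equation}

We work in the rectangle $R$ given by $0\leq\Re z\leq3$ and
$|\Im z-t|\leq h$. Its ordinates lie in the interior of $I$. The function
\[Q(z)=e^{-h/2}\cos(\Re z-3/2)\cosh(\Im z-t)\]
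is positive and harmonic on $R$, and $Q(z)\leq1$ when $\Im z=t$. When
$h-1\leq|\Im z-t|\leq h$ we have $Q(z)\gg e^{h/2}$. If $c$ is large, this
exceeds any prescribed constant multiple of $H+\log T$. Since
$D(z)\ll y\leq H$ on $R$, we see from \eqref{convex} that $Q$ majorizes
each of $u-V$, $w$ and $\log y$ on this part of $R$.

First we show that $e^{w(\de+it)}$ is small. The inequality
\[u(z)-V\leq P[g_V](z)+Q(z)+\frac{\Re z}{\de}+O(1)\]
holds on the four sides of $R$, hence throughout $R$. In particular
$u(\de+it)\leq V+O(1)$. On the other hand, $D$ is the Poisson integral of
its boundary values, so
\[\Re D(\de+it)\geq\Re D(it)-\omega(t)\geq V+\La-\sqrt\La.\]
For large $\La$ it follows that
\begin{equation}\label{small}
e^{w(\de+it)}\leq1/2.
\end{equation}

Next we show that the same quantity is close to $1$. Let $U$ be the Poisson
integral of $\mathbf 1_I(\tau)\max(w(i\tau),0)$. As $\Re D(it)\geq V$, we
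have $\ka w(i\tau)\leq g_V(\tau)+|D(i\tau)-D(it)|$ for $\tau\in I$. Hence
$U(\de+it)\leq(1+\sqrt\La)/\ka\leq\La/32$, and \eqref{mono} yields
\begin{equation}\label{Ubound}
U(\si+it)\leq\frac{\si\log y}{32},\qquad\si\geq\de.
\end{equation}
By \eqref{right} and the maximum principle, $w\leq W$ on $R$, where
$W=U+Q+A_1$ and $A_1>0$ is a suitable constant.

Fix $\de\leq\si\leq2$, and let $R_\si$ be the rectangle
$\si/2\leq\Re z\leq2$, $|\Im z-t|\leq h-1$. For $z\in R_\si$ the disc of
radius $\si/2$ about $z$ lies in $R$. By Harnack's inequality,
$w\leq W\leq3W(z)$ on the concentric disc of radius $\si/4$. So
Lemma~\ref{Lemma3} gives
\[v(z)\leq3W(z)+\log(4/\si),\qquad z\in R_\si.\]
On the right side of $R_\si$ we also have $v\leq-\log y+O(1)$ by
\eqref{right}, while on the horizontal sides $\log y\leq W$. Consequently
\[v(z)+\frac12\left(\Re z-\frac\si2\right)\log y\leq
4W(z)+\log\frac1\si+O(1)\]
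on the boundary of $R_\si$. Since $v$ is subharmonic, this holds on all of
$R_\si$. Taking $z=\si+it$ and using \eqref{Ubound}, we arrive at
\[e^{v(\si+it)}\ll\si^{-1}y^{-\si/8},\qquad\de\leq\si\leq2.\]
The function $\si\mapsto e^{w(\si+it)}$ is continuous. Away from finitely
many points it is smooth, and its derivative $e^w\Re\Psi$ has modulus at
most $e^v$. Therefore, by \eqref{right} and $y\geq e^\La$,
\[|e^{w(\de+it)}-1|\ll\frac1y+\int_\de^2y^{-\si/8}\frac{d\si}{\si}
\ll e^{-\La/8}.\]
For large $\La$ this contradicts \eqref{small}.\qed

\medskip

\noindent\emph{Proof of Lemma~\ref{Lemma2}.} We shall choose constants
$\nu_0$, $p_0$, $\ell$, $\eta$, $\La$ in this order. Until the last step
the implied constants are independent of $\ell$, $\eta$ and $\La$. Take an
integer $\nu_0>1/(1/2-\theta)$. Let $\cN$ be the set of prime powers
$p^\nu\leq y$ with $p>p_0$ and $\nu\leq\nu_0$, and put
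\[\Delta^2=\sum_{n\in\cN}\frac{|b(n)|^2}{n}.\]
By \eqref{coef}, the terms $n\notin\cN$ contribute $O(1)$ to $S(y)$ and to
$D(it)$. Also $S(H)-S(y)\ll1/\eta$, so that $\Delta^2=S(H)+O(1/\eta)$.

In this proof the letter $j$ indexes blocks of primes. Let $y_j=y^{3^{-j}}$
for $j\geq0$, and let $\cN_j$ consist of those $p^\nu\in\cN$ with
$y_{j+1}<p\leq y_j$. We retain only the finitely many nonempty blocks.
Their elements satisfy $y_{j+1}<n\leq y_j^{\nu_0}$, so \eqref{coef} gives
$\sum_{n\in\cN_j}|b(n)|^2/n\ll1$.

We begin with a random model. Let $\chi$ be completely multiplicative, with
the $\chi(p)$ independent and uniformly distributed on the unit circle. Put
\[X_j=\Re\sum_{n\in\cN_j}\frac{b(n)\chi(n)}{\sqrt n},\qquad
Y_j(\tau)=\sum_{n\in\cN_j}\frac{b(n)\chi(n)(n^{-i\tau}-1)}{\sqrt n},\]
and $X=\sum_jX_j$, $Y(\tau)=\sum_jY_j(\tau)$. Each prime contributes at most
$\nu_0$ terms, and these contributions are independent with mean zero. So
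Hoeffding's inequality gives
\begin{equation}\label{hoeff}
\EE\,e^{a|X_j|}\ll_a1\quad(a>0),\qquad
\|Y_j(\tau)\|_4\ll\min(1,|\tau|\log y_j).
\end{equation}
The contribution $X_{(p)}$ of a prime $p$ to $X$ is $O(p^{\theta-1/2})$ and
has variance $v_p/2$, where $v_p=\sum_{p^\nu\in\cN}|b(p^\nu)|^2p^{-\nu}$.
Hence for complex $|z|\leq2K+2$ and large $p$,
\[\EE\,e^{zX_{(p)}}=\exp\bigl(z^2v_p/4+O(v_pp^{\theta-1/2})\bigr),\]
with a constant independent of $p_0$. By \eqref{coef}, the sum
$\sum_{p>p_0}v_pp^{\theta-1/2}$ tends to $0$ uniformly as $p_0\to\infty$. We
fix $p_0$ so large that, for $|z|\leq2K+2$,
\begin{equation}\label{mgf}
|\EE\,e^{zX_j}|\asymp1,\qquad
\EE\,e^{zX}=\exp(z^2\Delta^2/4+\vartheta)\quad\text{with }|\vartheta|\leq1/4.
\end{equation}

Let $\ell$ be a large integer, $\ell_j=2^j\ell$, and
$E_j(x)=\sum_{m=0}^{\ell_j}x^m/m!$. For complex $x$,
\begin{equation}\label{taylor}
|E_j(x)|\leq e^{|x|},\qquad
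|E_j(x)-e^x|+\frac{|x|^{\ell_j}}{\ell_j!}\leq e^{-\ell_j+e|x|}.
\end{equation}
We shall use the weight $|M|^2$, where
\[M=\int_{-1}^1(1-\xi^2)e^{-i\xi\la\Delta^2}N(\la+i\xi)\,d\xi,\qquad
N(z)=\prod_jE_j(zX_j).\]
For $\xi,\xi'\in[-1,1]$, the estimates \eqref{hoeff}--\eqref{taylor} show
that
\[\gamma_j:=\EE\bigl[E_j((\la+i\xi)X_j)E_j((\la-i\xi')X_j)\bigr]
=\bigl(1+O(e^{-\ell_j})\bigr)\EE\,e^{(2\la+i\xi-i\xi')X_j}.\]
So for large $\ell$ we have $|\gamma_j|\asymp1$ and
\begin{equation}\label{kernel}
e^{-i(\xi-\xi')\la\Delta^2}\prod_j\gamma_j=
\exp\bigl(\la^2\Delta^2-(\xi-\xi')^2\Delta^2/4+\vartheta'\bigr),
\qquad|\vartheta'|\leq1/2.
\end{equation}
The blocks are independent and $\Re e^{\vartheta'}\asymp1$, therefore
\begin{equation}\label{norm}
\|M\|_2^2\asymp Z,\qquad Z:=\frac{e^{\la^2\Delta^2}}{1+\Delta}.
\end{equation}

The same calculation gives a more general upper bound. Suppose that in the
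definition of $M$ we replace $1-\xi^2$ by any function that is $O(1)$. Then
the $L^2$-norm remains $O(\sqrt Z)$. Suppose that we also replace one factor
$E_j((\la+i\xi)X_j)$ by a variable that depends only on $\xi$ and the $j$-th
block and has $L^2$-norm at most $B$. Then $\gamma_j$ in \eqref{kernel} is
replaced by a number of modulus at most $B^2$, so the $L^2$-norm becomes
$O(B\sqrt Z)$. Using \eqref{hoeff}, and summing over $j$ for the second
estimate, we infer that
\begin{equation}\label{twist1}
\|MX_j\|_2\ll\sqrt Z,\qquad
\|MY(\tau)\|_2\ll\sqrt Z\,\log(2+|\tau|\log y).
\end{equation}
Next, we have the identity
\[XN(z)=N'(z)+\sum_jX_j\frac{(zX_j)^{\ell_j}}{\ell_j!}
\prod_{l\neq j}E_l(zX_l).\]
By \eqref{hoeff} and \eqref{taylor}, the sum over $j$ contributes to $MX$ a
term of norm $\ll\sum_je^{-\ell_j}\sqrt Z\ll\sqrt Z$. Integration by parts
gives
\[\int_{-1}^1(1-\xi^2)e^{-i\xi\la\Delta^2}(N'-\la\Delta^2N)(\la+i\xi)\,d\xi
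=-2i\int_{-1}^1\xi e^{-i\xi\la\Delta^2}N(\la+i\xi)\,d\xi,\]
and so
\begin{equation}\label{twist2}
\|M(X-\la\Delta^2)\|_2\ll\sqrt Z.
\end{equation}

Now we specialize to $\chi(n)=n^{-it}$ and take
$\eta=1/(4\nu_0(1+3\ell))$. Each variable whose norm appears in
\eqref{norm}--\eqref{twist2} is a linear combination of the orthonormal
variables $\chi(m)\overline{\chi}(n)$ with $(m,n)=1$ and
\[mn\leq y^{\nu_0}\prod_jy_j^{\nu_0\ell_j}\leq y^{\nu_0(1+3\ell)}=H^{1/4}.\]
The frequencies $\log(m/n)$ are at least $H^{-1/2}$ apart. By the mean
value theorem of Montgomery and Vaughan \cite{MV}, the integral over
$t\in J$ of the squared modulus of such a combination equals
$2h+O(H^{1/2})$ times its squared $L^2$-norm. In particular
\begin{equation}\label{mass}
\int_J|M|^2\,dt\asymp HZ.
\end{equation}

Let $\mu$ be the probability measure on $J$ proportional to $|M|^2dt$.
Recall that $\Re D(it)=X+O(1)$ and $D(it+i\tau)-D(it)=Y(\tau)+O(1)$. From
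\eqref{twist1} and \eqref{twist2} we get
\[\int X_j^2\,d\mu\ll1,\qquad\int|\Re D(it)-\la\Delta^2|\,d\mu\ll1,\]
\[\int\omega\,d\mu\ll\int_{-\infty}^\infty
\frac{\de\log(2+|\tau|\log y)}{\de^2+\tau^2}\,d\tau\ll\log\La.\]
Since $\sum_j\ell_j^{-2}\ll\ell^{-2}$, Chebyshev's inequality lets us fix
$\ell$ so that
\begin{equation}\label{good}
(K+1)|X_j|\leq\ell_j/10\quad\text{for all }j
\end{equation}
outside a set of $\mu$-measure at most $1/4$. For large $\La$, Markov's
inequality gives $\mu(\cG_\la)\geq3/4$. So the points of $\cG_\la$ which
satisfy \eqref{good} carry at least half of the integral \eqref{mass}. At
these points \eqref{taylor} gives
\[|E_j((\la+i\xi)X_j)|\leq(1+e^{-\ell_j/2})e^{\la X_j},\qquad|\xi|\leq1,\]
whence $M\ll e^{\la X}\ll_\La e^{\la^2\Delta^2}$. We conclude that
$\meas\cG_\la\gg_\La HZe^{-2\la^2\Delta^2}$. This proves
Lemma~\ref{Lemma2}, and with it Theorem~\ref{Th1}.\qed

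\medskip

\noindent\emph{Proof of Corollaries~\ref{Cor1} and \ref{Cor2}.} By
\eqref{hypH} and \eqref{coef}, the sum of $|b_j(p^\nu)|^2p^{-\nu}$ over all
$p$ and all $\nu\geq2$ converges. By \eqref{coef} we also have
\[\sum_{p\leq H}\frac{|b(p)|^2}{p}\bigl(1-p^{-1/\log H}\bigr)+
\sum_{p>H}\frac{|b(p)|^2}{p^{1+1/\log H}}\ll1.\]
The ramified Rankin--Selberg factors are bounded above and below on
$\Re s\geq1$, because $2\theta<1$. Hence
\begin{align*}
S(H)&=\sum_{j,l}k_jk_l\,\Re\sum_p
\frac{b_j(p)\overline{b_l(p)}}{p^{1+1/\log H+i(t_j-t_l)}}+O(1)\\
&=\sum_{j,l}k_jk_l\log\left|L\left(1+\frac1{\log H}+i(t_j-t_l),
\pi_j\times\tilde\pi_l\right)\right|+O(1),
\end{align*}
and Corollary~\ref{Cor1} follows. For Corollary~\ref{Cor2} take every
$t_j=T$. At $s=1$ the function $L(s,\pi_j\times\tilde\pi_l)$ has a simple
pole if $j=l$, and is holomorphic and nonzero otherwise \cite{JS,Sh}.\qed

\section{Proof of Theorem~\ref{Th2}}

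We keep the notation of Section~\ref{sec3}. Apply Lemma~\ref{Lemma2} with
$K+2$ in place of $K$, and fix $\La$ so that Lemma~\ref{Lemma1} also holds.
Since $H\geq T^\ep$, we now have $1/\de\asymp\log T$. Put
\[\la_n=\frac{V+2\La+3\La n}{\Delta^2},\qquad
0\leq n\leq\frac{\Delta^2}{V+\Delta}.\]
As $\Delta^2=S+O(1)$ is large, these numbers lie in $[0,K+2]$ and satisfy
$\la_n^2\Delta^2=V^2/S+O(1)$. The sets $\cG_{\la_n}$ are disjoint, and
Lemma~\ref{Lemma1} applies at each of their points with the given $V$.
Therefore
\begin{equation}\label{offline}
\meas\{t:P[g_V](\de+it)\geq1\}\gg\frac{H}{1+V/\sqrt S}\,e^{-V^2/S}.
\end{equation}
By \eqref{coef} we have $S\ll\log\log T$, so the right hand side is at
least $T^{\ep/2}$. Theorem~\ref{Th2} is thus a consequence of
\eqref{offline} and the following estimate.

\begin{Lemma}\label{Lemma4}
Let $V\geq0$ and $E=\{t\in I:u(it)>V\}$. Then
\[\meas\{t\in\RR:P[g_V](\de+it)\geq1\}\ll\meas E+\log T.\]
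\end{Lemma}

\noindent\emph{Proof.} Write $g=g_V$ and $U=P[g]$. By \eqref{convex} we have
$g\ll\log T$. We first show that if $t\in I$ is at distance at least $1$
from the endpoints of $I$, then
\begin{equation}\label{reverse}
g(t)\leq8U(\rho+it)+O(1+\rho/\de),\qquad\rho>0.
\end{equation}
This is trivial for $\rho\geq1/8$, so let $\rho<1/8$. The Poisson integral
of the indicator function of $|\tau-t|>1/4$ equals $1/2$ on the semicircle
$|z-it|=1/4$, $\Re z>0$, and it is $O(\Re z)$ for $|z-it|\leq1/8$. So
\eqref{convex} and the maximum principle in the half disc give
\[u(\si+i\tau)-V\leq U(\si+i\tau)+O(\si\log T),\qquad
\si>0,\quad|\si+i\tau-it|\leq1/8.\]
By the functional equation, $|L_j(1/2-\si+ix)|$ equals $|L_j(1/2+\si+ix)|$
times the $\si$-th power of the conductor and a ratio of gamma factors. The
numerator of this ratio has no poles for $\si\geq0$ by \cite{LRS,MS}.
Stirling's formula shows that the ratio is $\ll(3+|x|)^{O(\si)}$, uniformly
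for $0\leq\si\leq1/8$ (compare \cite[\S3]{Hc}). Hence
\[u(-\si+i\tau)\leq u(\si+i\tau)+O(1+\si\log T).\]
Averaging the subharmonic function $u$ over the disc $|z-it|\leq\rho$, we
obtain
\[u(it)-V\leq\frac{2}{\pi\rho^2}\int_0^\rho\int_{t-\rho}^{t+\rho}
U(\si+i\tau)\,d\tau\,d\si+O(1+\rho\log T).\]
By the semigroup property of the Poisson kernel and \eqref{mono}, the inner
integral is at most $2\pi\rho\,U(\rho+\si+it)\leq4\pi\rho\,U(\rho+it)$. This
proves \eqref{reverse}.

Let $a=1/100$, and let $\Omega$ be the union of all open intervals in which
$E$ has density greater than $a^2$. The Hardy--Littlewood maximal inequality
gives $\meas\Omega\ll\meas E$. The function
\[d(t)=\de+\operatorname{dist}(t,\RR\setminus\Omega)\]
is Lipschitz with constant $1$. For every $\tau$, the interval
$|t-\tau|<d(\tau)$ contains a point outside $\Omega$, so it meets $E$ in a
set of measure at most $2a^2d(\tau)$. Also $d(t)\geq d(\tau)/2$ when
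$|t-\tau|\leq d(\tau)/2$. Treating this range and its complement separately,
we find that
\begin{equation}\label{inner}
\int_E\frac{a\,dt}{a^2d(t)^2+(t-\tau)^2}\leq
\frac{8a}{d(\tau)}+\frac{4a}{d(\tau)}=\frac{12a}{d(\tau)}.
\end{equation}

Consider the finite quantity $\cI=\int_Eg(t)\,d(t)^{-1}dt$. The points
within distance $1$ of the endpoints of $I$ contribute
$O(\de^{-1}\log T)$. At the other points we apply \eqref{reverse} with
$\rho=a\,d(t)$, write out the Poisson integral, and use \eqref{inner}. The
result is
\[\cI\leq\frac{96a}{\pi}\,\cI+O\left(\frac{\meas E+\log T}{\de}\right).\]
Since $96a/\pi<1/2$, it follows that $\de\,\cI\ll\meas E+\log T$.

Finally, for $t\notin\Omega$ we have $\de+|t-\tau|\geq d(\tau)$. Therefore
\[\int_{\RR\setminus\Omega}U(\de+it)\,dt\leq\frac{\de}{\pi}\int_Eg(\tau)
\int_{\de+|x|\geq d(\tau)}\frac{2\,dx}{(\de+|x|)^2}\,d\tau
=\frac{4\de}{\pi}\,\cI.\]
So the set where $U(\de+it)\geq1$ has measure at most
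$\meas\Omega+4\de\,\cI/\pi$, which is $\ll\meas E+\log T$. This proves
Lemma~\ref{Lemma4}, and with it Theorem~\ref{Th2}.\qed

\begin{thebibliography}{99}

\bibitem{Ah} L. V. Ahlfors, \emph{An extension of Schwarz's lemma}, Trans.
Amer. Math. Soc. \textbf{43} (1938).

\bibitem{AF} A. Akbary, B. Fodden, \emph{Lower bounds for power moments of
$L$-functions}, Acta Arith. \textbf{151} (2012).

\bibitem{AB1} L.-P. Arguin, E. Bailey, \emph{Large deviation estimates of
Selberg's central limit theorem and applications}, Int. Math. Res. Not.
(2023).

\bibitem{AB2} L.-P. Arguin, E. Bailey, \emph{Lower bounds for the large
deviations of Selberg's central limit theorem}, Mathematika \textbf{71}
(2025).

\bibitem{ABR} L.-P. Arguin, P. Bourgade, M. Radziwi\l\l, \emph{The
Fyodorov--Hiary--Keating conjecture.~I}, arXiv:2007.00988.

\bibitem{AC} L.-P. Arguin, N. Creighton, \emph{Lower bounds for the large
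deviations and moments of the Riemann zeta function on the critical line},
arXiv:2603.01711.

\bibitem{Ch} V. Chandee, \emph{On the correlation of shifted values of the
Riemann zeta function}, Q. J. Math. \textbf{62} (2011).

\bibitem{CFKRS} J. B. Conrey, D. W. Farmer, J. P. Keating, M. O. Rubinstein,
N. C. Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math.
Soc. \textbf{91} (2005).

\bibitem{Cu1} M. J. Curran, \emph{Correlations of the Riemann zeta
function}, Mathematika \textbf{70} (2024).

\bibitem{Cu2} M. J. Curran, \emph{Lower bounds for shifted moments of the
Riemann zeta function}, arXiv:2405.08725.

\bibitem{DKM} B. Durkan, N. Karak, K. Mahatab, \emph{Sharp lower bounds for
shifted moments of Dedekind zeta functions}, arXiv:2609.01101.

\bibitem{GKT} S. Gun, G. Kumar, D. Thakur, \emph{Lower bounds for moments of
$L$-functions}, arXiv:2608.30061.

\bibitem{Ha1} M. V. Hagen, \emph{Sharp conditional moment bounds for
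products of $L$-functions}, arXiv:2409.19780.

\bibitem{Ha2} M. V. Hagen, \emph{Sharp unconditional moment bounds for
products of $L$-functions}, arXiv:2609.11619.

\bibitem{Hc} G. Harcos, \emph{Uniform approximate functional equation for
principal $L$-functions}, Int. Math. Res. Not. (2002).

\bibitem{Hp} A. J. Harper, \emph{Sharp conditional bounds for moments of the
Riemann zeta function}, arXiv:1305.4618.

\bibitem{HS} W. Heap, K. Soundararajan, \emph{Lower bounds for moments of
zeta and $L$-functions revisited}, Mathematika \textbf{68} (2022).

\bibitem{HB} D. R. Heath-Brown, \emph{Fractional moments of the Riemann
zeta-function}, J. London Math. Soc. (2) \textbf{24} (1981).

\bibitem{IK} H. Iwaniec, E. Kowalski, \emph{Analytic number theory}, Amer.
Math. Soc., 2004.

\bibitem{JS} H. Jacquet, J. A. Shalika, \emph{On Euler products and the
classification of automorphic representations I, II}, Amer. J. Math.
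\textbf{103} (1981).

\bibitem{Ji} Y. Jiang, \emph{On Hypothesis H of Rudnick and Sarnak},
arXiv:2507.20653.

\bibitem{LRS} W. Luo, Z. Rudnick, P. Sarnak, \emph{On the generalized
Ramanujan conjecture for $GL(n)$}, Proc. Sympos. Pure Math. \textbf{66},
Part 2, Amer. Math. Soc., 1999.

\bibitem{MV} H. L. Montgomery, R. C. Vaughan, \emph{Hilbert's inequality},
J. London Math. Soc. (2) \textbf{8} (1974).

\bibitem{MS} W. M\"uller, B. Speh, \emph{Absolute convergence of the
spectral side of the Arthur trace formula for $GL_n$}, Geom. Funct. Anal.
\textbf{14} (2004).

\bibitem{RS1} M. Radziwi\l\l, K. Soundararajan, \emph{Continuous lower
bounds for moments of zeta and $L$-functions}, Mathematika \textbf{59}
(2013).

\bibitem{RS2} M. Radziwi\l\l, K. Soundararajan, \emph{Moments and
distribution of central $L$-values of quadratic twists of elliptic curves},
Invent. Math. \textbf{202} (2015).

\bibitem{Ra1} K. Ramachandra, \emph{Some remarks on the mean value of the
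Riemann zeta-function and other Dirichlet series I, II}, Hardy--Ramanujan J.
\textbf{1} (1978) and \textbf{3} (1980).

\bibitem{Ra2} K. Ramachandra, \emph{On the mean-value and omega-theorems for
the Riemann zeta-function}, Tata Institute of Fundamental Research, 1995.

\bibitem{Sh} F. Shahidi, \emph{On certain $L$-functions}, Amer. J. Math.
\textbf{103} (1981).

\end{thebibliography}

\end{document}
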